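\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\md}{\mathrm d}
\newcommand{\me}{\mathrm e}
\newcommand{\mi}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cM}{\mathcal M}
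\newcommand{\cF}{\mathcal F}

\title{Almost sure fast dynamo action in the Kazantsev model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper proves that a Gaussian, white-in-time, homogeneous and non-helical velocity field on the three-dimensional torus can be an almost sure fast dynamo: every nonzero magnetic field grows exponentially with probability one, at a rate that stays positive as the resistivity tends to zero. Every smooth nondegenerate ensemble acquires this property when an arbitrarily weak fine-scale component, of any prescribed finite smoothness, is added. The main tool is a two-sided version of the modified stochastic parabolicity condition of Du, Liu and Zhang, which turns moment estimates into lower bounds for sample paths.
\end{abstract}

\section{Introduction}

Magnetic fields in stars and galaxies are thought to be sustained by the turbulent motion of a conducting fluid. The standard stochastic model of this process, due to \citet{Kaz}, is the linear system of stochastic PDEs
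\begin{equation}\label{eq:main}
\md B=\kappa\Delta B\,\md t+\sum_r\big(B\cdot\nabla\sigma_r-\sigma_r\cdot\nabla B\big)\circ\md w^r_t,\qquad \operatorname{div}B=0,
\end{equation}
which we consider on $\T^3=(\R/2\pi\Z)^3$. Here $\kappa>0$ is the resistivity, the $w^r$ are independent Wiener processes, and the velocity is the time derivative of a homogeneous incompressible Gaussian field $V=\sum_r\sigma_rw^r$. We call $V$ an \emph{almost sure fast dynamo} if there are $\gamma,\kappa_0>0$ such that
\[
\liminf_{t\to\infty}\frac1t\log\|B_t\|_{L^2}\ge\gamma\quad\text{a.s.}
\]
for all $\kappa\in(0,\kappa_0]$ and all nonzero deterministic initial fields. The order of limits matters: $t\to\infty$ comes first, so the field is folded down to the resistive scale, where it can cancel. See \citet{CG} for the fast dynamo problem in general.

Most of the literature on \eqref{eq:main} concerns moments, which satisfy closed equations; see \citet{Kaz}, \citet{BR} and \citet{CFKV}. Pathwise growth is understood when $\kappa=0$, where it reduces to products of random matrices, and for velocity fields on $\R^3$ that are linear in $x$, by \citet{ZRMS}. Another line of work constructs dynamos from specially designed flows, as in \citet{CSV} and \citet{Row}. We also recall 2026 preprints of these authors, which we have not consulted, announcing fast dynamos on $\T^3$ for deterministic and for randomly renewed flows. Our claim is therefore not the bare existence of a fast dynamo. It concerns Kazantsev's model, where there is no mean flow and no sequence of stirring phases to design. To our knowledge, no almost sure fast dynamo was known in this model.

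Even for passive scalars, almost sure lower bounds are recent. \citet{HPRY} bound the top Lyapunov exponent over the stochastic Navier--Stokes flow from below by $-C\kappa^{-q}$, $q>3$, and list the dynamo problem among their motivations. \citet{CC} obtain a negative lower bound, uniform in $\kappa$, for two particular white-in-time flows; see also \citet{Sta}. A dynamo requires a uniform lower bound that is \emph{positive}. Second moments alone give no lower bound at all, as the following example shows.

\begin{example}\label{ex:one}
The equation $\md v=v_{xx}\,\md t+\mi\mu v_x\,\md w_t$, discussed by \citet{DLZ}, has the solutions
\[
v=\exp\{\mi nx-(1+\mu^2/2)n^2t-\mu nw_t\},\qquad \E|v|^2=\me^{(\mu^2-2)n^2t}.
\]
For $\mu^2\ge2$ the mean energy does not decrease. Yet almost every path decays, at a rate that is unbounded in $n$.
\end{example}

The idea of \citet{DLZ} is to apply It\^o's formula to the $p$th power of a Hilbert norm and to discard, from the extra term, a part of the noise that acts skew-symmetrically. For an equation $\md y=\mathcal Ay\,\md t+\sum_rL_ry\,\md w^r$, their modified stochastic parabolicity (MSP) condition takes the integrated form
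\begin{equation}\label{eq:msp}
2\br{\mathcal Ay,y}+\sum_r|L_ry|^2+(p-2)\sum_r|(L_r-S_r)y|^2\le C|y|^2,\qquad S_r^*=-S_r.
\end{equation}
They use it to bound $p$th moments from above. We use it to bound \emph{paths from below}, by pairing \eqref{eq:msp} for $p=4$ with the reverse inequality for $p=2$ in an equivalent norm. In terms of the two squared norms, the condition reads as follows.

\begin{defn}[TSP condition]
Continuous adapted processes $X,X^*$ with $0\le X\le X^*\le AX$ satisfy the \emph{two-sided parabolicity (TSP) condition} with constants $A\ge1$ and $K>0$ if $\me^{-Kt}X_t^2$ is a local supermartingale and $\me^{Kt}X^*_t$ is a local submartingale.
\end{defn}

\begin{lem}\label{lem:tsp}
If the TSP condition holds and $X_0>0$ is deterministic, then there are $C,c>0$, depending only on $A$, such that
\[
\Prob\Big(\inf_{s\le t}X_s\le\theta X_0\Big)\le C\me^{Kt}\theta^{c}\qquad\forall\,t,\theta>0.
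\]
\end{lem}

The growth itself comes from the mechanism of \citet{ZRMS}. Under a linear strain with Lyapunov exponents $\lambda,0,-\lambda$, the wave vectors in a slab of thickness $\me^{-\lambda T}$ avoid the resistive scale up to time $T$, and their energy is multiplied by about $\me^{2\lambda T}$. An arbitrary field need not have any energy in this slab, so we let a weak fine-scale noise deposit some there. That noise with a power-law spectrum moves energy from high to low frequencies is the ``high-frequency stochastic instability'' of \citet{HR} and \citet{HPRY}. Lemma~\ref{lem:tsp} is used twice: to show that the deposited energy is rarely cancelled later, and to bound the loss, uniformly in $\kappa$, when the mechanism fails.

Section~\ref{sec:main} states the results. Section~\ref{sec:int} proves Lemma~\ref{lem:tsp} and verifies the TSP condition for \eqref{eq:main}. Section~\ref{sec:forms} extends the estimates to forms with variable symbols by freezing the coefficients. The main results are proved in Section~\ref{sec:growth}, and Section~\ref{sec:comments} discusses the condition and the scope of the theorem.

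\section{Main results}\label{sec:main}

The torus carries normalised Lebesgue measure, and $\br\xi=(1+|\xi|^2)^{1/2}$. A \emph{mode} is a pair $(k,A)$ with $k\in\Z^3\setminus\{0\}$, $A\in\R^3$ and $A\cdot k=0$. A \emph{Kazantsev ensemble} is a countable sum
\[
V(t,x)=\sum_{(k,A)}\sqrt2\,A\big(\cos(k\cdot x)\,w_t+\sin(k\cdot x)\,w'_t\big),\qquad
\mathfrak s(V):=\sum_{(k,A)}|A|^2|k|^2<\infty,
\]
where every mode has its own independent pair $w,w'$. Thus $\mathfrak s(V)=\frac12\E|\nabla V(1,x)|^2$ measures the strain. The law of $V$ is invariant under translations and under the reflection $V(x)\mapsto-V(-x)$, so the mean helicity vanishes.

With $L_rB=B\cdot\nabla\sigma_r-\sigma_r\cdot\nabla B$, the It\^o form of \eqref{eq:main} is
\begin{equation}\label{eq:ito}
\md B=\Big(\kappa\Delta+\sum_{(k,A)}(A\cdot\nabla)^2\Big)B\,\md t+\sum_rL_rB\,\md w^r_t .
\end{equation}
This system is coercive for $\kappa>0$. For every divergence-free $B_0\in L^2$ it has a unique solution with paths in $C_tL^2\cap L^2_{t,\mathrm{loc}}H^1$, which is a strong Markov process \citep{KR}.

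\begin{assumption}
We fix $\beta>5/2$ and an ensemble $V^0$, the \emph{base flow}, such that
\begin{enumerate}
\item[\rm i)] $\sum|A|^2|k|^n<\infty$ for every $n$;
\item[\rm ii)] the matrices $A\otimes k$ generate the Lie algebra $\mathfrak{sl}_3(\R)$.
\end{enumerate}
\end{assumption}

The six shear modes $(e_m,e_n)$, $m\ne n$, are an example. Put
\[
\alpha_n(j)=\br j^{-\beta-1}\,j\times e_n,\qquad j\in\R^3,\quad n=1,2,3 .
\]
For $\eps,\hbar\in(0,1)$, the \emph{fine flow} $V^{\eps,\hbar}$ is the ensemble, independent of $V^0$, with modes
\[
\big(k,\ \eps^{1/2}\hbar^{5/2}\alpha_n(\hbar k)\big),\qquad n=1,2,3,
\]
where $k$ runs through one element of each pair $\pm k\ne0$. Its correlation length is $\hbar$, it satisfies $\mathfrak s(V^{\eps,\hbar})\le C(\beta)\eps$, and it is of class $C^m$ in $x$ for every $m<\beta-3/2$.

\begin{thm}\label{thm:main}
There are $\gamma,\eps_0,C>0$, depending only on $V^0$ and $\beta$, with the following property. For each $\eps\in(0,\eps_0]$ there are $\hbar_0,q>0$ such that, if $\hbar\le\hbar_0$, $0<\kappa\le\eps^2\hbar^2$, and $B_0\in L^2$ is nonzero and divergence-free, then the solution of \eqref{eq:main} with $V=V^0+V^{\eps,\hbar}$ satisfies
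\begin{equation}\label{eq:result}
\|B_t\|_{L^2}\ge\mathcal D^{-1}\me^{\gamma t}\|B_0\|_{H^{-\beta-1}}\quad\forall\,t\ge0
\end{equation}
for a random variable $\mathcal D$ with $\E\,\mathcal D^{q}\le C$. In particular, $V$ is an almost sure fast dynamo.
\end{thm}

\begin{cor}\label{cor:dense}
For every $m$, the almost sure fast dynamos of class $C^m$ are dense among Kazantsev ensembles for the distance $(\E|\nabla V(1,x)-\nabla V'(1,x)|^2)^{1/2}$, under a suitable coupling.
\end{cor}

\begin{rem}
The rate $\gamma$ does not depend on the strength $\eps$ of the perturbation. By \eqref{eq:ito}, the mean field $\E B_t$ solves a heat equation, so the growth is not a mean-field effect.
\end{rem}

\section{Integral estimates for the induction system}\label{sec:int}

From now on $V=V^0+V^{\eps,\hbar}$, $\hbar\le\eps$ and $\nu:=\kappa/\hbar^2\le\eps^2$. Unless stated otherwise, constants depend only on $V^0$ and $\beta$.

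We measure frequencies in units of $1/\hbar$. Let $D=-\mi\hbar\nabla$ and $\Gamma=\hbar\Z^3$, and write $B=\sum_{\xi\in\Gamma}\hat B(\xi)\me^{\mi\xi\cdot x/\hbar}$. For a weight $\varpi$, put $|B|_\varpi^2=\sum\varpi(\xi)|\hat B(\xi)|^2$, and let $\|B\|_s$ be the norm with weight $\br\xi^{2s}$. The two weights we need are
\[
\omega(\xi)=\frac{\br\xi^{-2\beta}}{1+\nu|\xi|^2},\qquad \omega_1(\xi)=\br\xi^{-2\beta-2}\le\omega(\xi).
\]
Uniformly in $\nu$, both satisfy $|\nabla^n\varpi|\le C_n\br\xi^{-n}\varpi$, and $\varpi(\xi+j)$ is comparable to $\varpi(\xi)$ when $|j|\le\br\xi/2$.

\begin{thm}\label{thm:apriori}
If $\eps$ is small enough and $|B_0|_\omega=1$, then for all $T,\theta>0$ and all bounded stopping times $\tau$,
\begin{gather}
\Prob\Big(\inf_{t\le T}|B_t|_\omega^2\le\theta\Big)\le C\me^{CT}(\theta/\eps)^c,\label{eq:loss}\\
\E\int_0^\tau\|B_t\|_{-\beta}^2\,\md t\le1+C\,\E\int_0^\tau|B_t|_\omega^2\,\md t.\label{eq:diss}
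\end{gather}
\end{thm}

The proof is given at the end of the section. We first prove Lemma~\ref{lem:tsp}, by iterating a Paley--Zygmund argument.

\begin{proof}[Proof of Lemma~\ref{lem:tsp}]
The nonnegative local supermartingale $\me^{-Kt}X^2$ is a supermartingale. Hence the values of $X^*$ at stopping times in a bounded interval are bounded in $L^2$, and $\me^{Kt}X^*$ is a true submartingale. Put $\vartheta=(2\me A)^{-1}$, $\tau_0=0$, and
\[
\tau_{n+1}=(\tau_n+1/K)\wedge\inf\{t\ge\tau_n:X_t\le\vartheta X_{\tau_n}\}.
\]
Call step $n$ \emph{full} if $\tau_{n+1}=\tau_n+1/K$, and let $\pi_n$ be the probability of this given $\cF_{\tau_n}$. Optional stopping and the Cauchy--Schwarz inequality give
\[
\me^{-1}X_{\tau_n}\le A\,\E[X_{\tau_{n+1}}\mid\cF_{\tau_n}]\le A\big(\vartheta+\sqrt{\me\pi_n}\big)X_{\tau_n}.
\]
So $\pi_n\ge\bar\pi:=(4\me^3A^2)^{-1}$. The number $J_n$ of full steps among the first $n$ therefore satisfies $\E\me^{-J_n}\le(1-\bar\pi/2)^n$. Since $X\ge\vartheta^nX_0$ on $[0,\tau_n]$,
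\[
\Prob\Big(\inf_{s\le t}X_s<\vartheta^nX_0\Big)\le\Prob(\tau_n<t)\le\Prob(J_n<Kt)\le\me^{Kt}(1-\bar\pi/2)^n .
\]
The lemma follows by choosing $n$ with $\vartheta^{n+1}\le\theta<\vartheta^n$; for $\theta\ge1$ it is trivial.
\end{proof}

One consequence is a small-ball estimate for martingales whose quadratic variation is nearly deterministic. See \citet{LPS} for related results in discrete time.

\begin{cor}\label{cor:ball}
Let $\cM$ be a continuous local martingale in a Hilbert space, with deterministic initial value and scalar quadratic variation $\br{\cM}$. There are absolute constants $C,c>0$ such that, for all $T,v,\theta>0$,
\[
\Prob\big(\|\cM_T\|^2\le\theta v,\ |\br{\cM}_T-v|\le\theta v\big)\le C\theta^c .
\]
\end{cor}

\begin{proof}
Let $R=(1+2\theta)v-\br{\cM}$, and stop all processes when $R=0$. Put $X=\|\cM\|^2+3R$ and $X^*=3\|\cM\|^2+3R$. Then $X^*$ is a local martingale, and the drift of $X^2$ is at most $(4\|\cM\|^2-4X)\,\md\br{\cM}\le0$. So the TSP condition holds with $A=3$ and $K=1/T$. We have $X_0\ge3v$, while $X_T\le10\theta v$ on the event in question.
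\end{proof}

We now write \eqref{eq:ito} in Fourier variables. Rescale each mode to $(j,a)=(\hbar k,A/\hbar)$, which preserves $|A||k|$, and let $J=a\otimes j$, so that $Jb=(j\cdot b)a$. The two operators $L_r$ of this mode are $(L_++L_-)/\sqrt2$ and $(L_+-L_-)/(\mi\sqrt2)$, where
\[
L_\pm=\me^{\pm\mi j\cdot x/\hbar}\ell_\pm(D),\qquad \ell_\pm(\xi)=\mi\big(\pm J-(a\cdot\xi)I\big).
\]
Its It\^o correction is $L_+L_-=L_-L_+=-(a\cdot D)^2$. Moreover,
\begin{equation}\label{eq:curl}
\ell_\pm(\xi)b=\mi(\xi\pm j)\times(a\times b)\qquad\text{if }\xi\cdot b=0 .
\end{equation}
For a matrix function $h(\xi)$, write $h_\pm=h(\xi\pm j)$, $s=a\cdot\xi$ and $s'=a\cdot(\xi+p)$. Expanding the products gives
\begin{align}
E_{j,a}h(\xi,p)&:=\sum_\pm\ell_\pm(\xi+p)^*h_\pm\,\ell_\pm(\xi)-(s^2+s'^2)h\label{eq:E1}\\
&\phantom{:}=ss'(h_++h_--2h)-(a\cdot p)^2h-s'(h_+-h_-)J\notag\\
&\qquad-sJ^{\top}(h_+-h_-)+J^{\top}(h_++h_-)J.\label{eq:E2}
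\end{align}
The fine modes have $|a|^2\le\eps\hbar^3\br j^{-2\beta}$, and $2\beta-2>3$. Hence, for all $\xi\in\R^3$,
\begin{equation}\label{eq:sums}
\sum_{\rm fine}|a|^2\br j^2\le C\eps,\qquad
\sum_{|j|\ge\br\xi/8}|a|^2\br{\xi\pm j}^{2-2\beta}\le C\eps\br\xi^{-2\beta}.
\end{equation}
The second sum may include the base modes: by Assumption i) they contribute at most $C\hbar^{2\beta-2}\br\xi^{-2\beta}$.

\begin{lem}\label{lem:energy}
For $\varpi\in\{\omega,\omega_1\}$, the drift of $|B|_\varpi^2$ equals
\[
-2\nu\sum_\xi|\xi|^2\varpi(\xi)|\hat B(\xi)|^2+F_\varpi+O(1)|B|_\varpi^2,\qquad 0\le F_\varpi\le C\eps\|B\|_{-\beta}^2,
\]
and its quadratic variation has density at most $C|B|_\varpi^2\big(|B|_\varpi^2+\eps\|B\|_{-\beta}^2\big)$. In addition,
\begin{equation}\label{eq:feed}
F_{\omega_1}\ge c_0\eps\|B\|_{-\beta}^2-C|B|_{\omega_1}^2\quad\text{for some }c_0>0.
\end{equation}
\end{lem}

\begin{proof}
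Each mode contributes the multiplier $E_{j,a}\varpi(\xi,0)$ to the drift. If $|j|\le\br\xi/2$, this is $O(|a|^2|j|^2\varpi)$ by \eqref{eq:E2} and Taylor's formula. If $|j|>\br\xi/2$, the term $-2s^2\varpi$ in \eqref{eq:E1} obeys the same bound. These contributions sum to $O(\mathfrak s(V))|B|^2_\varpi$. By \eqref{eq:curl}, what remains is
\[
F_\varpi:=\sum_\xi\sum_{|j|>\br\xi/2}\sum_\pm\varpi(\xi\pm j)\big|(\xi\pm j)\times(a\times\hat B(\xi))\big|^2,
\]
and \eqref{eq:sums} gives its upper bound.

For the martingale part we use the cancellation in \eqref{eq:msp}. The operator
\[
S_r=-\varpi^{-1/2}(D)\,(\sigma_r\cdot\nabla)\,\varpi^{1/2}(D)
\]
is skew-symmetric for $|\cdot|_\varpi$. So the density is at most $4|B|_\varpi^2\sum_r|(L_r-S_r)B|_\varpi^2$, and the last sum equals
\[
\sum_\xi\sum_{(j,a)}\sum_\pm\big|\big(\varpi^{1/2}(\xi\pm j)\ell_\pm(\xi)+\mi\varpi^{1/2}(\xi)\,a\cdot\xi\big)\hat B(\xi)\big|^2 .
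\]
Splitting again at $|j|=\br\xi/2$ bounds this by $C|B|_\varpi^2+2F_\varpi$.

To prove \eqref{eq:feed}, keep in $F_{\omega_1}$ only the fine modes for which $k=\xi\pm j$ has $|k|\le1$. For large $|\xi|$ and $b=\hat B(\xi)$, they contribute at least
\[
c\,\eps\hbar^3\sum_{k\in\Gamma,\,|k|\le1}\ \sum_n\big|k\times(\alpha_n(k-\xi)\times b)\big|^2 .
\]
With $u=\xi/|\xi|$ we have $\br\xi^\beta\alpha_n(k-\xi)=-u\times e_n+O(|\xi|^{-1})$. Since $b\cdot u=0$,
\[
\sum_n\big|k\times((u\times e_n)\times b)\big|^2=|k\times u|^2|b|^2 .
\]
So the contribution is at least $c_0\eps\br\xi^{-2\beta}|b|^2$ once $|\xi|$ exceeds a constant. The remaining frequencies are absorbed in $C|B|_{\omega_1}^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apriori}]
Note that $\nu|\xi|^2\omega=\br\xi^{-2\beta}-\omega$. By Lemma~\ref{lem:energy}, the drift of $|B|_\omega^2$ is at most $-\|B\|_{-\beta}^2+C|B|_\omega^2$ for small $\eps$. This gives \eqref{eq:diss}.

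For $z>0$ let $X^z=\eps|B|_\omega^2+z|B|_{\omega_1}^2$. By the same lemma,
\begin{align*}
\text{drift of }(X^z)^2&\le\big(-4+C(\eps+z)\big)\,\eps\|B\|_{-\beta}^2\,X^z+C(X^z)^2,\\
\text{drift of }X^z&\ge\big(-2+(c_0-2\eps)z\big)\,\eps\|B\|_{-\beta}^2-CX^z,
\end{align*}
where the second line uses $\nu\le\eps^2$. Fix $z_0$ small and $z_1$ large. For all small $\eps$, the pair $(X^{z_0},X^{z_1})$ then satisfies the TSP condition with $A=z_1/z_0$ and $K=C$. Since $\eps|B|_\omega^2\le X^{z_0}\le C|B|_\omega^2$, Lemma~\ref{lem:tsp} yields \eqref{eq:loss}.
\end{proof}

\section{Estimates for forms with variable symbols}\label{sec:forms}

The fine flow changes the phases of high frequencies substantially. This section shows that it nevertheless has little effect on quadratic forms with smooth symbols.

For a matrix symbol $h(x,\xi)=\sum_{m\in\Z^3}\me^{\mi m\cdot x}h_m(\xi)$, let $\Op(h)=\sum_m\me^{\mi m\cdot x}h_m(D)$. We write $h[b]=\bar b\cdot hb$, and $\br{\cdot,\cdot}$ for the Hermitian product in $L^2$ or $\mathbf C^3$. The first lemma is an elementary form of the standard comparison with anti-Wick quantisation.

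\begin{lem}\label{lem:freeze}
There is an isometry $W:L^2(\T^3)\to L^2(\T^3\times\Gamma)$ with the following property. Suppose that the matrices $r_m(\xi,p)$ satisfy
\[
\sum_m\br m\sup_{\xi\in\R^3,\,|p|\le|m|}\big(|r_m|+|\nabla_{\xi,p}r_m|\big)\le R,
\]
and put $r(x,\xi)=\sum_m\me^{\mi m\cdot x}r_m(\xi,0)$. Then
\[
\Big|\sum_{m,\xi}\br{r_m(\xi,\hbar m)\hat v(\xi),\hat u(\xi+\hbar m)}-\br{r\,Wv,Wu}\Big|\le CR\hbar^{1/2}\|u\|_0\|v\|_0 .
\]
\end{lem}

\begin{proof}
Choose a real function $\psi$ supported in $\{|x|\le\hbar^{1/2}\}$ with $\|\psi\|_0=1$ and $\|D\psi\|_0\le C\hbar^{1/2}$. Let $Wv(x,\cdot)$ be the Fourier coefficients of $\psi(\cdot-x)v$. Then $W$ is an isometry. Integrating in $x$ shows that $\br{r\,Wv,Wu}$ equals the double sum above with $r_m(\xi,\hbar m)$ replaced by
\[
\sum_{z\in\Gamma}\hat\psi(z)\,\overline{\hat\psi(z-\hbar m)}\;r_m(\xi+z,0).
\]
We have $\sum_z|z||\hat\psi(z)||\hat\psi(z-\hbar m)|\le C\hbar^{1/2}$ and $|\int\psi^2\me^{-\mi m\cdot x}-1|\le|m|\hbar^{1/2}$. So the two amplitudes differ by at most $C\hbar^{1/2}\br m\sup(|r_m|+|\nabla r_m|)$. The Cauchy--Schwarz inequality in $\xi$ finishes the proof.
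\end{proof}

For a matrix function of $\xi$, put $\|h\|_{\mathcal X}=\max_{n\le3}\sup_\xi\br\xi^n|\nabla^nh|/\omega$. For a symbol, put
\[
[h]=\sup_x\|h(x,\cdot)\|_{\mathcal X}+\hbar^{1/2}\sum_m\br m^{\beta+3}\|h_m\|_{\mathcal X}.
\]
Regularity in $x$ thus enters only with the factor $\hbar^{1/2}$. Lemma~\ref{lem:freeze}, applied to the amplitudes $\omega(\xi+p)^{-1/2}h_m(\xi)\omega(\xi)^{-1/2}$, gives
\begin{equation}\label{eq:bdd}
|\br{\Op(h)v,u}|\le C[h]\,|v|_\omega|u|_\omega .
\end{equation}

\begin{prop}\label{prop:fine}
Let $H=\Op(h)$, and let $B\in L^2$ be divergence-free. Then
\begin{gather}
\Big|\sum_{r\ \rm fine}\Big(\tfrac12\br{HL_r^2B,B}+\tfrac12\br{HB,L_r^2B}+\br{HL_rB,L_rB}\Big)\Big|\le C\eps[h]\,\|B\|_{-\beta}^2,\label{eq:fine1}\\
\sum_{r\ \rm fine}\big|\br{HL_rB,B}+\br{HB,L_rB}\big|^2\le C\eps[h]^2\,|B|_\omega^2\|B\|_{-\beta}^2 .\label{eq:fine2}
\end{gather}
\end{prop}

\begin{proof}
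Let $\Pi(\xi)=I-\chi_1(\xi)\,\xi\otimes\xi/|\xi|^2$, where $\chi_1$ is smooth, vanishes near $0$, and equals $1$ for $|\xi|\ge1$. Then $\Pi(D)B=B$. The sum in \eqref{eq:fine1} is the double sum of Lemma~\ref{lem:freeze} with $u=v=\br D^{-\beta}B$ and
\[
r_m(\xi,p)=\br{\xi+p}^\beta\br\xi^\beta\sum_{\rm fine}\Pi(\xi+p)\,E_{j,a}h_m(\xi,p)\,\Pi(\xi).
\]
If $|j|\le\br\xi/2$, then by \eqref{eq:E2} the matrix $E_{j,a}h_m$ and its gradient are bounded by
\[
C|a|^2\br j^2\br p^2\omega(\xi)\|h_m\|_{\mathcal X}.
\]
If $|j|>\br\xi/2$, the last term of \eqref{eq:E1} obeys the same bound. For the other terms we use
\[
\ell_\pm(\xi)\Pi b=\mi(\xi\pm j)\times(a\times\Pi b)-\mi(1-\chi_1)(\xi\cdot b)\,a ,
\]
which bounds $\ell_\pm\Pi$ and its gradient by $C|a|\br{\xi\pm j}$. Those terms and their gradients are therefore at most $C|a|^2\br p\br{\xi\pm j}^{2-2\beta}\|h_m\|_{\mathcal X}$.

By \eqref{eq:sums}, $|r_m|+|\nabla r_m|\le C\eps\br p^{\beta+2}\|h_m\|_{\mathcal X}$. The same estimate with $h(x,\cdot)$ in place of $h_m$, and $p=0$, bounds $r(x,\xi)$ by $C\eps\|h(x,\cdot)\|_{\mathcal X}$. Lemma~\ref{lem:freeze} now gives \eqref{eq:fine1}.

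The left side of \eqref{eq:fine2} is the sum of $|\br{HL_\pm B,B}+\br{HB,L_\mp B}|^2$ over fine modes and signs. For a given mode let $\chi(\xi)=\chi_0(|j|/\br\xi)$, where $\chi_0$ is a smooth cutoff equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$. Split
\[
L_\pm=L_\pm\chi(D)+L_\pm(1-\chi(D)).
\]
By \eqref{eq:curl} and \eqref{eq:sums}, $\sum|L_\pm(1-\chi(D))B|_\omega^2\le C\eps\|B\|_{-\beta}^2$. So the second part is handled by \eqref{eq:bdd}.

For the first part take the upper sign; the lower one is the same with $-j$ in place of $j$. Put $\phi(\xi)=(a\cdot\xi)\chi(\xi)$, so that $|\nabla\phi|+|\nabla^2\phi|\le C|a|$, and put $\xi'=\xi+j+p$. The contribution is $\sum_{m,\xi}\br{d_m(\xi,p)\hat B(\xi),\hat B(\xi')}$ at $p=\hbar m$, where
\begin{align*}
-\mi d_m={}&\big(\phi(\xi')-\phi(\xi)\big)h_m(\xi)-\phi(\xi)\big(h_m(\xi+j)-h_m(\xi)\big)\\
&+\chi(\xi)h_m(\xi+j)J+\chi(\xi')J^\top h_m(\xi).
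\end{align*}
Thus $|d_m|+|\nabla d_m|\le C|a|\br j\br p\,\omega(\xi)\|h_m\|_{\mathcal X}$. Also, $d_m$ vanishes unless $|j|\le\br\xi/4$ or $|j|\le\br{\xi'}/4$. In either case $\omega(\xi)\le C\br p^{2\beta+2}\omega(\xi')$.

Apply Lemma~\ref{lem:freeze} to $(\omega(\xi)\omega(\xi'))^{-1/2}d_m$, with $v=\omega^{1/2}(D)B$ and $u=\me^{-\mi j\cdot x/\hbar}v$. It bounds the contribution by $C|a|\br j[h]\,|B|_\omega^2$. Squaring, summing with \eqref{eq:sums}, and using $|B|_\omega\le\|B\|_{-\beta}$ gives \eqref{eq:fine2}.
\end{proof}

We also use the standard semiclassical calculus \citep[Chapters 4 and 9]{Zw}, applied to periodic symbols and periodic functions on $\R^3$. Let $S^s$ be the class of symbols with $|\nabla_x^l\nabla_\xi^nh|\le C_{l,n}\br\xi^{s-n}$ for all $l,n$. Such operators are bounded from $\|\cdot\|_{s'+s}$ to $\|\cdot\|_{s'}$. Products and adjoints of operators correspond to products and adjoints of symbols, up to $\hbar$ times a symbol of the same order.

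For a volume-preserving diffeomorphism $\Phi$ with Jacobian matrix $M$, let $UB=M^{-1}(B\circ\Phi)$. The change of variables formula states that
\begin{equation}\label{eq:egorov}
U^*\Op(\tilde h)U=\Op(h+\hbar r),\qquad\text{where }\ \tilde h(x,\xi)=M^\top h\big(\Phi(x),M^{-\top}\xi\big)M .
\end{equation}
Here $\tilde h\mapsto r$ is linear and bounded on every $S^s$, uniformly in $\hbar$ and for $\Phi^{\pm1}$ in bounded sets of $C^\infty$. We call $h$ the \emph{Eulerian form} of $\tilde h$.

\section{Exponential growth of the magnetic field}\label{sec:growth}

The main step is the following estimate over one block of time. The number $\lambda>0$ is the Lagrangian Lyapunov exponent of $V^0$, introduced in Lemma~\ref{lem:osel}.

\begin{thm}\label{thm:block}
There is $\delta>0$ such that, with $\eps=\me^{-\lambda T/2}$,
\[
\lim_{T\to\infty}\ \limsup_{\hbar\to0}\ \sup_{0<\nu\le\eps^2}\ \sup_{|B_0|_\omega=1}\Prob\Big(\sup_{t\le T}|B_t|_\omega<\me^{\delta T}\Big)=0 .
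\]
\end{thm}

Let $\Phi_t$ be the stochastic flow of $V^0$. It consists of volume-preserving diffeomorphisms and is almost surely continuous in $t$ with values in $C^\infty$ \citep{Kun}. Write
\[
M_t=\nabla\Phi_t(x),\qquad N_t=M_t^{-\top},\qquad \xi_t=N_t\xi .
\]
Let $v_1,v_2,v_3$ be orthonormal eigenvectors of $N_T^\top N_T$, in order of increasing eigenvalue. For $\eta>0$, let $G_\eta$ be the compact set of those $x$ for which
\begin{equation}\label{eq:good}
|N_tv_1|\le\me^{-\lambda t+\eta T},\qquad|N_tv_2|\le\me^{\eta T},\qquad\|M_t^{\pm1}\|\le\me^{\lambda t+\eta T}\qquad\forall\,t\in[0,T].
\end{equation}

\begin{lem}\label{lem:osel}
There is $\lambda>0$ such that, for every $\eta>0$,
\[
\pi_T:=\sup_{x\in\T^3,\ |u|=1}\Prob\big(x\notin G_\eta\ \text{ or }\ |u\cdot v_3(x)|<\me^{-\eta T}\big)\to0\quad\text{as }T\to\infty .
\]
\end{lem}

\begin{proof}
By L\'evy's characterisation, $\md M_t=\sum\sqrt2\,(A\otimes k)M_t\circ\md\hat w^{k,A}_t$ with independent Wiener processes $\hat w^{k,A}$. So the law of $M$ does not depend on $x$. By Assumption ii) and H\"ormander's theorem, $M_1$ has a density on $SL_3(\R)$. Its support therefore generates $SL_3(\R)$, and the top Lyapunov exponent $\lambda$ is positive by the theorem of \citet{Fur}. Time reversal shows that $M_t^{-1}$ has the law of $M_t$. As $\det M_t=1$, the exponents are $\lambda,0,-\lambda$.

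We use Oseledets' theorem in the form given by \citet{Kai}. Almost surely, the limit $\Lambda=\lim(N_t^\top N_t)^{1/2t}$ exists, and both $\log\|N_t\Lambda^{-t}\|$ and $\log\|\Lambda^tN_t^{-1}\|$ are $o(t)$. The function $t\mapsto\log|\Lambda^tv|$ is convex. Hence
\[
|N_tv|\le\me^{o(T)}|N_Tv|^{t/T},
\]
uniformly over unit vectors $v$ and $t\le T$. So \eqref{eq:good} holds almost surely for all large $T$.

Finally, the line $\R v_3$ converges to the line $\mathfrak l$ of vectors that $M_t$ contracts at rate $\lambda$. We have $\mathfrak l=M_1^{-1}\mathfrak l'$ with $\mathfrak l'$ independent of $M_1$, so the law of $\mathfrak l$ is absolutely continuous. Thus $\Prob(|u\cdot v_3|<\me^{-\eta T})\to0$, uniformly in $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:block}]
We choose first $\delta\le\lambda/20$, then $\eta\le\delta$ small compared with $\delta$, and then $T$ large. Constants $C$ in exponents depend only on $\beta$. Constant factors and powers of $T$ are absorbed into $\me^{C\eta T}$. Put $t_1=2\delta T/\lambda$.

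Let $\tau$ be the first time at which $|B_t|_\omega=\me^{\delta T}$ or $\int_0^t\|B_s\|_{-\beta}^2\,\md s=\me^{3\delta T}$, capped at $T$. Let $\mathfrak F$ be the event that neither equality occurs on $[0,T]$. By \eqref{eq:diss} and Markov's inequality,
\begin{equation}\label{eq:red}
\Prob\Big(\sup_{t\le T}|B_t|_\omega<\me^{\delta T}\Big)\le\Prob(\mathfrak F)+CT\me^{-\delta T}.
\end{equation}

Let $U_t$ be the operator of \eqref{eq:egorov} for $\Phi_t$, and set $\tilde B_t=U_tB_t$. For smooth $\psi$, the field $\psi_t=U_t^*\psi$ solves $\md\psi_t=-\sum_{r\ \rm base}L_r^*\psi_t\circ\md w^r_t$. In the product rule for $\br{B_t,\psi_t}$ all terms of the base flow cancel. Hence, in $H^{-1}$,
\begin{equation}\label{eq:lag}
\md\tilde B_t=-\nu'\,U_t|D|^2B_t\,\md t+\sum_{r\ \rm fine}U_tL_rB_t\,\md w^r_t .
\end{equation}
Here $\frac12\sum_{\rm fine}L_r^2=-(\nu'-\nu)|D|^2$ by cubic symmetry, and $\nu\le\nu'\le C\eps$.

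We now \emph{condition on the whole path of the base flow}. The fine Wiener processes are independent of it, so \eqref{eq:lag} remains valid for almost every path, and objects built from $\Phi$ become deterministic. Below, $o(1)$ denotes a quantity that tends to zero as $\hbar\to0$, with $T$ and the path fixed, uniformly in $t$, $\nu$ and $B_0$. ``Small $\hbar$'' is meant in the same sense.

On $G_{2\eta}$ the singular values of $N_T$ are distinct, by \eqref{eq:good} and $\det N_T=1$. So the projections $v_i\otimes v_i$ are smooth near $G_{2\eta}$, and $G_\eta$ lies in the interior of $G_{2\eta}$. Choose a smooth $\varphi:\T^3\to[0,1]$ equal to $1$ on $G_\eta$ and supported in $G_{2\eta}$. Choose a smooth cutoff $\rho$ with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Define
\begin{gather*}
f_t(x,\xi)=\varphi(x)\,\rho\big((\xi\cdot v_1)^2+(\xi\cdot v_2)^2+\me^{2\lambda T}(\xi\cdot v_3)^2\big)\exp\Big(-\nu'\int_t^T|\xi_s|^2\,\md s\Big),\\
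Y_t=\me^{3\lambda T/4}\Op(f_t\,v_1\otimes v_1)\tilde B_t .
\end{gather*}
On the support of $f_t$ we have $|\xi_s|\le3\me^{2\eta T}$ for all $s\le T$. In particular, the exponential factor in $f_t$ lies in $[1/2,1]$ there.

Let $g_t$ be the Eulerian form of $\me^{3\lambda T/2}f_t^2\,v_1\otimes v_1$. By \eqref{eq:good},
\begin{equation}\label{eq:g}
|g_t|\le\me^{3\lambda T/2-2\lambda t+4\eta T},
\end{equation}
and $g_t(y,\cdot)$ is supported in a subset of $\{|k|\le3\me^{2\eta T}\}$ of volume at most $C\me^{-\lambda T}$. Define
\[
q_t(y,\xi)[b]=\eps\int_{\R^3}\sum_ng_t(y,k)\big[k\times(\alpha_n(k-\xi)\times b)\big]\,\md k .
\]
Since $\eps=\me^{-\lambda T/2}$, Peetre's inequality gives
\begin{equation}\label{eq:q}
|\nabla_\xi^nq_t|\le\me^{-2\lambda t+C\eta T}\br\xi^{-2\beta-n},\qquad n\le3 .
\end{equation}
Let $\cM$ be $Y_0$ plus the martingale part of $Y$, stopped at $\tau$. It takes values in $L^2$.

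\begin{claim}\label{cl:1}
For $t<\tau$,
\begin{equation}\label{eq:qv}
\md\br{\cM}_t=\big(\Rea\br{\Op(q_t)B_t,B_t}+o(1)\|B_t\|_{-\beta}^2\big)\,\md t .
\end{equation}
For small $\hbar$, on $\mathfrak F$ we have $\|\cM_T\|_0^2\le\me^{-\delta T}$ and $\br{\cM}_T-\br{\cM}_{t_1}\le\me^{-\delta T/2}$.
\end{claim}

\begin{proof}
By \eqref{eq:lag} and \eqref{eq:egorov}, the density of $\br{\cM}$ is $\sum_{\rm fine}\sum_\pm\br{\Op(g')L_\pm B,L_\pm B}$, where $g'-g_t=O(\hbar)$ in every $S^s$. Use \eqref{eq:curl} and put $k=\xi\pm j$. The density becomes $\sum_{m,\xi}\br{r_m(\xi)\hat B(\xi),\hat B(\xi+\hbar m)}$, where
\[
\br{r_m(\xi)b,b'}=\eps\hbar^3\sum_{k\in\Gamma}\sum_n\big\langle g'_m(k)\big(k\times(\alpha_n(k-\xi)\times b)\big),\ (k+\hbar m)\times(\alpha_n(k-\xi)\times b')\big\rangle .
\]
Drop $\hbar m$, replace $g'$ by $g_t$, and replace the Riemann sum by the integral. This changes $r_m$ by $o(1)\br m^{-l}\br\xi^{-2\beta}$, for every $l$, and \eqref{eq:qv} follows.

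By \eqref{eq:q} and Lemma~\ref{lem:freeze}, on $\mathfrak F$,
\[
\br{\cM}_T-\br{\cM}_{t_1}\le\big(\me^{-4\delta T+C\eta T}+o(1)\big)\me^{3\delta T}\le\me^{-\delta T/2}.
\]

The operator $U_t|D|^2U_t^{-1}$ has principal symbol $|\xi_t|^2$, and $\partial_tf_t=\nu'|\xi_t|^2f_t$. So the principal terms in the drift of $Y$ cancel. As $f_t$ has compact support, that drift has norm $o(1)\|B_t\|_{-\beta-1}\le o(1)|B_t|_\omega$. Hence $\|\cM_T-Y_T\|_0=o(1)$ on $\mathfrak F$.

Finally, \eqref{eq:g} gives $|g_T|\le\me^{-\lambda T/2+C\eta T}\omega$. By Lemma~\ref{lem:freeze}, on $\mathfrak F$,
\[
\|Y_T\|_0^2\le\me^{-\lambda T/2+2\delta T+C\eta T}+o(1),
\]
which gives the bound on $\cM_T$.
\end{proof}

Next we show that $\br{\cM}_{t_1}$ is nearly deterministic. Let $\tilde q_t$ be the symbol whose Eulerian form is $q_t$. For $t\le t_1$, put
\[
\tilde h_t=\int_t^{t_1}\exp\Big(-2\nu\int_t^s|\xi_{s'}|^2\,\md s'\Big)\tilde q_s\,\md s,\qquad Z_t=\Rea\br{\Op(\tilde h_t)\tilde B_t,\tilde B_t}.
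\]
Then $Z_{t_1}=0$, and $Z_0$ is deterministic under the conditional law.

\begin{claim}\label{cl:2}
If $\delta=\delta(\beta,\lambda)$ is small enough, then for small $\hbar$ the conditional probability of
\[
\mathfrak F\cap\big\{|\br{\cM}_{t_1}-Z_0|>2\me^{-\delta T}\big\}
\]
is at most $C\me^{-2\delta T}$.
\end{claim}

\begin{proof}
Let $h_t$ be the Eulerian form of $\tilde h_t$. For $x\in G_{2\eta}$ and $s\le t_1$ we have $\|M_s^{\pm1}\|\le\me^{4\delta T}$. So the quadratic form $Q(\xi)=2\nu\int_t^s|\xi_{s'}|^2\,\md s'$ is within a factor $\me^{8\delta T}$ of $2\nu(s-t)|\xi|^2$. It follows that, for $n\le3$,
\[
|\nabla_\xi^n\me^{-Q}|\le\me^{C\delta T}\br\xi^{-n}\me^{-Q/2},\qquad\int_t^{t_1}\me^{-Q/2}\,\md s\le\frac{\me^{C\delta T}}{1+\nu|\xi|^2}.
\]
Together with \eqref{eq:q}, this gives $\sup_y\|h_t(y,\cdot)\|_{\mathcal X}\le\me^{C_1\delta T}$ with $C_1=C_1(\beta)$. We fix $\delta$ so that $(2C_1+9)\delta\le\lambda/2$.

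The same computation applies to all derivatives in $(x,\xi)$, with constants that depend on $T$ and the path. It shows that $\tilde h_t$ is bounded in $S^{-2\beta}$ and that $\nu\tilde h_t$ is bounded in $S^{-2\beta-2}$, uniformly in $\nu$. By linearity, the remainder in
\[
H_t:=U_t^*\Op(\tilde h_t)U_t=\Op(h_t+\hbar r_t)
\]
has both bounds as well. Since $\omega$ is comparable to $\min\{\br\xi^{-2\beta},\nu^{-1}\br\xi^{-2\beta-2}\}$, we conclude that
\[
[h_t+\hbar r_t]\le\me^{C_1\delta T}+o(1).
\]

Now apply It\^o's formula to $Z$, using \eqref{eq:lag}. We have $\partial_t\tilde h_t=2\nu|\xi_t|^2\tilde h_t-\tilde q_t$. So the time derivative of the symbol and the resistive term $-\nu|D|^2$ together contribute the drift
\[
-\Rea\br{\Op(q_t)B_t,B_t}+o(1)\|B_t\|_{-\beta}^2 .
\]
By \eqref{eq:qv}, this cancels $\md\br{\cM}$ up to $o(1)\|B_t\|^2_{-\beta}\,\md t$.

The remaining terms are those of Proposition~\ref{prop:fine} with $H=H_t$. Up to time $\tau\wedge t_1$, their drift integrates to at most $C\eps\me^{(C_1+3)\delta T}$ in absolute value, and their martingale has quadratic variation at most $C\eps\me^{(2C_1+5)\delta T}$. Both bounds are at most $C\me^{-4\delta T}$. The claim follows from Chebyshev's inequality.
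\end{proof}

It remains to bound $Z_0$ from below. Put $b=W\omega^{1/2}(D)B_0$. Then $|b(x,\xi)|^2$ is the density of a probability measure $\mu$ on $\T^3\times\Gamma$ that does not depend on the base flow. Consider the nonnegative quadratic form
\[
P_{x,\xi}(v)=\br\xi^{-2}\big(|\xi\times(b\times v)|^2+|b\times v|^2\big),\qquad v\in\R^3 .
\]
Its trace is $\br\xi^{-2}(|\xi|^2|b|^2+|\xi\cdot b|^2+2|b|^2)\ge|b|^2$. If $u(x,\xi)$ is a measurably chosen unit eigenvector for its largest eigenvalue, then $P_{x,\xi}(v)\ge\frac13|b|^2(u\cdot v)^2$. Let
\[
\mathcal E=\big\{(x,\xi):x\in G_\eta,\ |u(x,\xi)\cdot v_3(x)|\ge\me^{-\eta T}\big\}.
\]

\begin{claim}\label{cl:3}
For small $\hbar$, if $\mu(\mathcal E)\ge1/2$ then $Z_0\ge\me^{-\delta T/4}$.
\end{claim}

\begin{proof}
Since $\det M_t=1$, we have $N_ty\times N_tz=M_t(y\times z)$ and $M_ty\times M_tz=N_t(y\times z)$. Also, $\sum_n|\alpha_n(j)\cdot z|^2=\br j^{-2\beta-2}|j\times z|^2$. Substituting $N_tk$ for $k$ in the definition of $q_t$ gives
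\[
\tilde q_t(x,\xi)[b]=\me^{\lambda T}\int f_t(x,k)^2\,\br{N_t(k-\xi)}^{-2\beta-2}\,\big|M_t\big((k-\xi)\times(b\times(v_1\times k))\big)\big|^2\,\md k .
\]
Let $x\in G_\eta$ and $t\le1$. Write $k=k'+k_3v_3$ with $k'=k_1v_1+k_2v_2$, and restrict the integral to $|k'|\le1/2$ and $|k_3|\le\me^{-\lambda T}/2$. There $f_t\ge1/2$, and
\[
(k-\xi)\times(b\times(v_1\times k))=\pm k_2\,(k'-\xi)\times(b\times v_3)+O\big(\me^{-\lambda T}\br\xi|b|\big).
\]
When the first term is squared and integrated over the disc, the cross term is odd in $k'$ and vanishes. Since $b\times v_3$ lies in the complex span of $v_1,v_2$, the integral is at least $c\br\xi^2P_{x,\xi}(v_3)$. On $\mathcal E$ this dominates the error term, so
\[
\tilde q_t(x,\xi)[b]\ge\me^{-C\eta T}\br\xi^{-2\beta}|b|^2\qquad(t\le1).
\]
For $x\in G_\eta$ we also have
\[\int_0^1\exp\Big(-2\nu\int_0^s|\xi_{s'}|^2\,\md s'\Big)\md s\ge\frac{\me^{-C\eta T}}{1+\nu|\xi|^2}.
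\]
Hence $\tilde h_0[b]\ge\me^{-C\eta T}\omega|b|^2$ on $\mathcal E$, and $\tilde h_0\ge0$ everywhere. By Lemma~\ref{lem:freeze},
\[
Z_0=\int_{\T^3}\sum_\xi\omega^{-1}\tilde h_0[b]\,\md x+o(1)\ge\me^{-C\eta T}\mu(\mathcal E)-o(1),
\]
and the claim follows because $\eta$ is small compared with $\delta$.
\end{proof}

Suppose that $\mu(\mathcal E)\ge1/2$ and that $\hbar$ is small. By the three claims, on $\mathfrak F$ and outside an event of conditional probability $C\me^{-2\delta T}$,
\[
\|\cM_T\|_0^2\le\theta Z_0,\qquad|\br{\cM}_T-Z_0|\le\theta Z_0,\qquad\theta:=3\me^{-\delta T/4}.
\]
By Corollary~\ref{cor:ball}, the conditional probability of $\mathfrak F$ is at most $C\me^{-c\delta T}$. On the other hand, Lemma~\ref{lem:osel}, Fubini's theorem and Markov's inequality give $\Prob(\mu(\mathcal E)<1/2)\le2\pi_T$.

Take any sequence of parameters $(\hbar,\nu,B_0)$ with $\hbar\to0$. The reverse Fatou lemma, applied to the average over the base flow, gives
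\[
\limsup\Prob(\mathfrak F)\le2\pi_T+C\me^{-c\delta T}.
\]
With \eqref{eq:red}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $T$ by $\eps=\me^{-\lambda T/2}$, and normalise $|B_0|_\omega=1$. By \eqref{eq:loss}, $B_t$ never vanishes. Put $\tau_0=0$ and
\begin{gather*}
\tau_{n+1}=(\tau_n+T)\wedge\inf\{t\ge\tau_n:|B_t|_\omega=\me^{\delta T}|B_{\tau_n}|_\omega\},\\
R_n=\sup_{\tau_n\le t\le\tau_{n+1}}\big(|B_{\tau_n}|_\omega/|B_t|_\omega\big)^{1/T}.
\end{gather*}
By \eqref{eq:loss} and the strong Markov property, for $T\ge1$ and $s\ge0$,
\[
\Prob\big(T\log R_n>CT+s\mid\cF_{\tau_n}\big)\le\me^{-cs}.
\]
Hence $\E[R_n^2\mid\cF_{\tau_n}]\le C_2$ for all large $T$, with $C_2$ independent of $T$.

Choose $\pi>0$ with $\me^{-\delta}+(C_2\pi)^{1/2}\le\me^{-\delta/2}$. By Theorem~\ref{thm:block}, for all large $T$ and $\hbar\le\hbar_0(T)$, a step fails to gain the factor $\me^{\delta T}$ with conditional probability at most $\pi$. The Cauchy--Schwarz inequality gives
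\[
\E\big[|B_{\tau_{n+1}}|_\omega^{-1/T}\mid\cF_{\tau_n}\big]\le\me^{-\delta/2}\,|B_{\tau_n}|_\omega^{-1/T}.
\]
Thus $|B_{\tau_n}|_\omega\to\infty$ almost surely, and $\tau_n\to\infty$ by continuity of paths.

Let $\gamma=\delta/4$, $q=1/T$ and $\mathcal D=\sup_t\me^{\gamma t}/|B_t|_\omega$. Since $\tau_{n+1}\le(n+1)T$,
\[
\E\,\mathcal D^q\le\sum_{n\ge0}\me^{\gamma(n+1)}\,\E\big[|B_{\tau_n}|_\omega^{-1/T}R_n\big]\le C_2^{1/2}\me^{\gamma}\sum_{n\ge0}\me^{-n\delta/4}.
\]
Finally, $\|B\|_{H^{-\beta-1}}\le|B|_\omega\le\|B\|_{L^2}$, which gives \eqref{eq:result}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Keep finitely many modes of the given ensemble, and add an independent small multiple of the six shear modes. The result is arbitrarily close to the given ensemble and satisfies the Assumption. Apply Theorem~\ref{thm:main} with $\beta>\max\{m+3/2,\,5/2\}$ and $\eps$ small.
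\end{proof}

\section{More comments on the TSP condition and the theorem}\label{sec:comments}

Neither half of the TSP condition can be dropped from Lemma~\ref{lem:tsp}. In Example~\ref{ex:one}, take $X=X^*=|v|^2$. For $\mu=0$ the supermartingale half holds uniformly in $n$, and for $\mu^2=2$ the process $X$ is a martingale. In both cases the conclusion of the lemma fails as $n\to\infty$. The second case also shows that the power $X^2$ cannot be replaced by $X$, so a moment of order $p>2$ is needed. The next example explains the use of two norms.

\begin{example}
Let $\md y=\sqrt d\,z\,\md w_t$ and $\md z=-d\,z\,\md t$, with $d$ large. This models a rapidly dissipated high mode $z$ that feeds a low mode $y$. For $X=y^2+cz^2$, the submartingale half holds uniformly in $d$ only if $c\le1/2$, and the supermartingale half only if $c\ge3/2$. No single $c$ serves for both. However, the pair $X=y^2+\frac32z^2$, $X^*=3y^2+\frac32z^2$ satisfies the TSP condition for every $K>0$.
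\end{example}

The third dimension enters in Claim~\ref{cl:3}, through the neutral direction $v_2$. In the plane, the surviving wave vectors are nearly parallel to $v_1$, so $v_1\times k$ is exponentially small and the argument gives no growth. This agrees with Zeldovich's planar antidynamo theorem.

Theorem~\ref{thm:main} does not cover every ensemble. The fine flow has arbitrarily high but finite smoothness, because its power-law tail is what produces \eqref{eq:feed}. The proof also needs the two scales of the velocity field to be well separated. We do not know whether the conclusion holds for the base flow alone, or for an ensemble whose spectrum is a single power law.

\end{document}
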